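\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amsmath,amssymb,amsthm,mathtools,esint,enumitem}
\usepackage[a4paper,margin=0.9in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\B}{\mathsf B}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}

\title{\bfseries Classification of solutions of the Yamabe equation\\
on cones and on Ricci-flat manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $N$ be a closed manifold with $\Ric_N\ge\dim N-1$ that is not the unit
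sphere. We prove that every positive solution of the critical equation on the
cone over $N$, or on the product of this cone with a Euclidean space, is
independent of the $N$ variable. A solution defined near the vertex of the cone
either extends continuously or has Fowler asymptotics. We also prove that a
complete manifold with nonnegative Ricci curvature carries a positive solution
only if it is Euclidean. No growth or energy condition is imposed, and the
dimension is arbitrary. Thus the classification theorems of Caffarelli, Gidas
and Spruck need only a lower Ricci bound. As consequences, we find all metrics
of constant scalar curvature conformal to $\Sph^1\times N$ when $N$ is Einstein,
and we show that the positive Yamabe problem has no complete solution on any
complete Ricci-flat manifold. The main tool is a method of moving spheres that
acts on pairs of points and uses no symmetry of the background.
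\end{abstract}

\section{Introduction}\label{sec:introduction}

The positive singular Yamabe problem rests on the classification of positive
solutions of
\begin{equation}\label{eq:main}
 -\Delta u=\kappa u^p,\qquad p=\frac{n+2}{n-2},\qquad \kappa=\frac{n(n-2)}4,
\end{equation}
by Caffarelli, Gidas and Spruck \cite{cgs}. On $\R^n$ it gives the obstruction
for the once-punctured sphere. On $\R^n\setminus\{0\}$ it gives the model ends.
Its proof uses Euclidean reflections. We obtain the same classification from a
Ricci curvature bound alone. On a Ricci-flat background, \eqref{eq:main} says
that $u^{4/(n-2)}g$ has scalar curvature $n(n-1)$.

Given a closed connected manifold $(N,g_N)$ of dimension $l\ge2$ and an integer
$k\ge0$, put $n=k+l+1$ and
\[
 Z=\R^k\times(0,\infty)\times N,\qquad g_Z=|\dd x'|^2+\dd r^2+r^2g_N .
\]
We write $x=(x',r,\theta)$ and $|x|^2=|x'|^2+r^2$. For $k=0$, $Z$ is the cone
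over $N$ without its vertex.

\begin{theorem}\label{thm:global}
Assume that $\Ric_N\ge(l-1)g_N$ and that $N$ is not isometric to the unit
sphere. Then every positive smooth solution of \eqref{eq:main} on $Z$ is
independent of $\theta$.
\end{theorem}

Nothing is assumed as $r\to0$ or at infinity. Put $\beta=(n-2)/2$. A
\emph{Fowler profile} is a positive periodic solution, possibly constant, of
\begin{equation}\label{eq:fowler}
 v''-\beta^2v+\kappa v^p=0 .
\end{equation}
The other positive solutions of \eqref{eq:fowler} on $\R$ are the translates of
$(\cosh t)^{-\beta}$. For $k=0$, Theorem~\ref{thm:global} therefore gives the
complete list of solutions:
\[
 u=r^{-\beta}v(-\log r)\quad\text{with $v$ a Fowler profile},\qquad
 u=\Bigl(\frac{2\mu}{\mu^2+r^2}\Bigr)^{\beta}\quad\text{with }\mu>0 .
\]
These models also describe all local solutions.

\begin{theorem}\label{thm:local}
Let $N$ be as in Theorem~\ref{thm:global}, and let $u$ be a positive smooth
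solution of \eqref{eq:main} on $Z\cap\{|x|<2\}$. Write $\bar u(x',r)$ for its
average over $N$. For small $|x|$,
\begin{equation}\label{eq:local}
 u\le Cr^{-\beta},\qquad u=\bar u\,\bigl(1+O(r)\bigr).
\end{equation}
If $k=0$, then either $u$ has a finite positive limit at the vertex, or there is
a Fowler profile $v$ such that $u=r^{-\beta}v(-\log r)\bigl(1+O(r)\bigr)$.
\end{theorem}

The third result concerns entire solutions.

\begin{theorem}\label{thm:entire}
Let $(M^n,g)$ be complete and connected, with $n\ge3$ and $\Ric\ge0$. If
\eqref{eq:main} has a positive smooth solution $u$ on $M$, then $M$ is isometric
to $\R^n$ and $u=\bigl(2\mu/(\mu^2+|x-x_0|^2)\bigr)^\beta$ for some $\mu>0$ and
$x_0\in\R^n$.
\end{theorem}

For Einstein metrics we obtain the following counterparts of Obata's theorem
\cite{obata}. By a hyperbolic manifold of dimension one we mean a line or a
circle.

\begin{corollary}\label{cor:yamabe}
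\leavevmode
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item Let $(M^n,g)$ be complete, connected and Ricci-flat, with $n\ge3$, and not
isometric to $\R^n$. Every metric of constant scalar curvature conformal to $g$,
complete or not, is a constant multiple of $g$.
\item Let $N$ be as in Theorem~\ref{thm:global}, with $\Ric_N=(l-1)g_N$, and let
$\Sigma$ be a complete connected hyperbolic manifold. If a metric conformal to
the product $\Sigma\times N$ has positive constant scalar curvature, then its
conformal factor is a function on $\Sigma$.
\item For such $N$ and every $T>0$, the metrics of scalar curvature $n(n-1)$
conformal to $(\R/T\mathbb Z)\times N$ are exactly
$v(t)^{4/(n-2)}(\dd t^2+g_N)$, where $v$ is a $T$-periodic Fowler profile.
\end{enumerate}
\end{corollary}

Han, Jiang, Wang, Xiong and Zhang \cite{part3} proved that a finitely punctured
smooth closed manifold of positive Yamabe constant has a complete conformal
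metric of positive constant scalar curvature, unless it is the once-punctured
round sphere. Chen and Ma \cite{chenma} also treated two or more punctures. For
infinite singular sets see Li and Zhang \cite{lizhang26} and the announcement in
\cite{part3}. By \cite{part1,part2}, nonremovable isolated singularities on
arbitrary smooth backgrounds have Fowler asymptotics exactly when $n\le29$.

Our results show what happens to this picture when the end is not Euclidean. The
Fowler ends persist: by Theorem~\ref{thm:local} they are the only ends at the
vertex of any Ricci-flat cone, in every dimension. The single exception in
\cite{part3}, on the other hand, is one member of a large family. It consists of
all complete Ricci-flat manifolds, with any volume growth and no condition on
the curvature at infinity. In particular, the existence theorem fails if the
puncture is allowed to be an orbifold point. The conformal compactification of a
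nonflat Ricci-flat ALE space is a counterexample, by
Corollary~\ref{cor:yamabe}(i).

When $N$ is the unit sphere, Theorems~\ref{thm:global} and~\ref{thm:local}
correspond to the results of \cite{cgs}; see also \cite{kmps}. In that case
bubbles centered off the singular set are additional solutions.
Corollary~\ref{cor:yamabe}(iii) for the sphere is due to Schoen \cite{schoen}
and Kobayashi \cite{kobayashi}. For other $N$, the earlier results known to us
concern restricted classes of solutions. Gidas and Spruck \cite{gs} and
Bidaut-V\'eron and V\'eron \cite{bvv} treated homogeneous solutions. Licois and
V\'eron \cite{lv} studied symmetry on cylinders under additional hypotheses.
Petean \cite{petean} computed the Yamabe constant of $\R\times N$, and
Dolbeault, Esteban and Loss \cite{del} proved symmetry of solutions of finite
energy on cylinders. Fowler solutions have infinite energy and are not Einstein,
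and we do not know an integral identity that detects their symmetry. On
hyperbolic manifolds the reduced equation in Corollary~\ref{cor:yamabe}(ii) can
have many solutions; see \cite{bps}.

Theorem~\ref{thm:entire} was proved under decay or energy conditions by
Fogagnolo, Malchiodi and Mazzieri \cite{fmm} and by Catino and Monticelli
\cite{cm}. Such conditions were removed for $n=3$ in \cite{cm}, and for $n\le5$
by Ciraolo, Farina and Polvara \cite{cfp}. We know of no earlier proof for
$n\ge6$ without an additional hypothesis. Viaclovsky \cite{viaclovsky} had shown
that compactified hyperk\"ahler ALE spaces carry no orbifold metric of constant
scalar curvature in their conformal class.

Some hypothesis on $N$ is needed in Theorem~\ref{thm:global}. If $k=0$ and the
first nonzero eigenvalue of $N$ is less than $n-2$, then minimization on $N$
gives a solution $r^{-\beta}V(\theta)$ with $V$ nonconstant. We do not treat
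metrics that are only asymptotically conical, and we prove no new existence
theorem.

\subsection*{Overview of the proofs}

\noindent\textit{Replacing a reflection by a pair of points.}
In $\R^n$, two points $x,y$ with $u(x)>u(y)$ determine one sphere whose
inversion exchanges them and makes $u$ agree with its Kelvin transform at these
points. Its size and position depend only on the two values of $u$ and on
distances. The same formulas therefore assign a Euclidean ball to a pair of
points of $Z$, although $Z$ has no corresponding inversion. We show that none of
these balls avoids the singular set. This is the conclusion that the method of
moving spheres \cite{lizhu,lizhang} would give, and it implies symmetry.

\medskip\noindent\textit{The inequality at an extremal pair.}
We maximize a function of the ball over all pairs. At a maximum we move $x$
freely, and we move $y$ by the Euclidean inversion in Fermi coordinates along
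the geodesic joining them. The distance then differs from its Euclidean value by
a second-order term whose trace is an integral of $-\Ric$. This sign is all that
the comparison needs. The idea comes from the mirror coupling of Kendall
\cite{kendall} and the two-point maximum principle of Andrews and Clutterbuck
\cite{ac}. Here the two points move at different speeds, in the ratio prescribed
by $u$, so that the nonlinear terms cancel. A separate barrier shows that an
extremal pair cannot escape to the singular set unless $N$ is round.

\medskip\noindent\textit{Complete manifolds.}
A general complete manifold has no exact radial function with which to localize
the preceding argument. We use instead the function $P$ of \cite{wang,cfp},
which encodes the identities of \cite{obata,gs}. The product $u(\sup P-P)$ is
superharmonic for the background metric. Together with a volume estimate for
superlevel sets of $u$, this yields a growth lemma for $P$. Iterating it gives
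Schoen's Harnack inequality under $\Ric\ge0$, and then
Theorem~\ref{thm:entire}.

\section{Moving spheres for pairs of points}\label{sec:pairs}

In Sections~\ref{sec:pairs}--\ref{sec:local}, $N$ satisfies the hypotheses of
Theorem~\ref{thm:global}. Then $Z$ has nonnegative Ricci curvature, and
$\operatorname{diam}N<\pi$ by the theorems of Myers and Cheng. The metric
completion $\overline Z$ is obtained by adding the \emph{edge}
$\mathcal S=\{r=0\}\cong\R^k$. Any two points of $Z$ are joined by a minimizing
geodesic in $Z$. It lies in the flat sector over a minimizing geodesic of $N$,
and
\begin{equation}\label{eq:distance}
 d(x,y)^2=|x'-y'|^2+r_x^2+r_y^2-2r_xr_y\cos d_N(\theta_x,\theta_y).
\end{equation}

\subsection{Comparison pairs and their balls}

Write $\zeta=(\zeta',\zeta'')\in\R^k\times\R^{l+1}=\R^n$ and
$r(\zeta)=|\zeta''|$. On both $Z$ and $\R^n$, let $\Pi$ be the $1$-Lipschitz map
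with components $(x',r)$. A \emph{comparison pair} for distinct $x,y\in Z$ is a
pair $a,b\in\R^n$ such that
\[
 \Pi a=\Pi x,\qquad \Pi b=\Pi y,\qquad |a-b|=d:=d(x,y).
\]
By \eqref{eq:distance} it exists, and it is unique up to $O(l+1)$. For
$\omega>0$, consider the ball of Apollonius
\[
 \B(a,b,\omega)=\{\zeta\in\R^n:|\zeta-b|>e^{\omega/2}|\zeta-a|\}.
\]
It contains $a$ and shrinks as $\omega$ increases. Its center $z$ and radius
$\lambda$ satisfy
\begin{equation}\label{eq:ball}
 \begin{gathered}
 z=\frac{e^\omega a-b}{e^\omega-1},\qquad
 \lambda=\frac{d}{2\sinh(\omega/2)},\qquad
 |a-z|=e^{-\omega/2}\lambda,\qquad |b-z|=e^{\omega/2}\lambda,\\
 |z''|^2-\lambda^2=\frac{e^\omega r_x^2-r_y^2}{e^\omega-1}
       -\frac{e^\omega|x'-y'|^2}{(e^\omega-1)^2}.
 \end{gathered}
\end{equation}
Let $\xi\mapsto\xi^*$ be the inversion in its boundary, with conformal factor
$J(\xi)=\lambda^2/|\xi-z|^2$. Then $a^*=b$ and $J(a)=e^\omega$. For every
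$\xi\ne z$ in the ball,
\begin{equation}\label{eq:same-ball}
 \B(\xi,\xi^*,\log J(\xi))=\B(a,b,\omega).
\end{equation}

Call a ball $\B$ \emph{free} if $|z''|>\lambda$. For a free ball put
\[
 \rho_1=\min_{\overline\B}r=|z''|-\lambda,\qquad
 \rho_2=\min_{\overline\B}\frac{r}{|\zeta|^2}
       =\frac{|z''|-\lambda}{|z|^2-\lambda^2}.
\]
The inversion $\zeta\mapsto\zeta/|\zeta|^2$ preserves the class of free balls
and exchanges $\rho_1$ and $\rho_2$. Fix $\eps_1,\eps_2>0$ and define
\[
 \Psi(\B)=(\rho_1-\eps_1)_+(\rho_2-\eps_2)_+
\]
for free balls, and $\Psi(\B)=0$ for all other balls. If $\Psi(\B)>0$, then $\B$
lies in the compact region $\{r\ge\eps_1,\ r\ge\eps_2|\zeta|^2\}$. Let
$\K\subset Z$ be the compact set defined by the same two inequalities.

By \eqref{eq:ball}, $\Psi(\B(a,b,\omega))$ is given by a formula in the
variables $(x',r_x^2,y',r_y^2,d,\omega)$. We regard these as independent
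variables. The formula is smooth where it is positive.

\begin{lemma}\label{lem:monotone}
Let $a\ne b$ be points of $\R^n$ and suppose $\Psi(\B(a,b,\omega))>0$. At the
corresponding values of the variables, $\partial_d\Psi<0$ and
$\partial_\omega\Psi>0$. For each $c_0>0$ there is $c>0$ such that
$\partial_\omega\Psi\ge c/d$ whenever $\Psi\ge c_0$ and $\lambda\ge c_0$.
\end{lemma}

\begin{proof}
When only $d$ increases, $z'$ and $|z''|^2-\lambda^2$ stay fixed and $\lambda$
increases. Hence $\rho_1=(|z''|^2-\lambda^2)/(|z''|+\lambda)$ and $\rho_2$ have
negative derivatives.

Next consider any variation of the ball with $\dot\lambda=-1$ and
$|\dot z|\le1$. The boundary moves strictly inward at all of its points except
possibly one. Thus $\dot\rho_i\ge0$, with equality only if the minimum defining
$\rho_i$ is attained at the exceptional point. The two minima are attained at
different points. Indeed, the gradients
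\[
 \nabla\log r=\frac{\zeta''}{r^2},\qquad
 \nabla\log\frac r{|\zeta|^2}=\frac{\zeta''}{r^2}-\frac{2\zeta}{|\zeta|^2}
\]
are parallel only if $\zeta'=0$, and then they are opposite. It follows that
$\dot\Psi>0$. This derivative has a positive lower bound on the compact set of
balls with $\Psi\ge c_0$ and $\lambda\ge c_0$. Finally, \eqref{eq:ball} gives
$|\partial_\omega z|=\lambda^2/d$ and
$\partial_\omega\lambda=-(\lambda^2/d)\cosh(\omega/2)$.
\end{proof}

For a positive function $u$ on a subset of $Z$, put $w=-\beta^{-1}\log u$. Given
$\delta\ge0$ and a comparison pair $a,b$ for $x,y$, define
\[
 \Psi_u^\delta(x,y)=\Psi\bigl(\B(a,b,w(y)-w(x)-\delta)\bigr)
 \quad\text{if }w(y)-w(x)>\delta,
\]
and $\Psi_u^\delta(x,y)=0$ otherwise. Write $\Psi_u=\Psi_u^0$. When
$w(y)>w(x)$, we call $\B(a,b,w(y)-w(x))$ \emph{the ball of the pair} $(x,y)$.
The function $\Psi_u^\delta$ is bounded. It is continuous away from the
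diagonal, because $\lambda\to\infty$ as $\omega\to0$. It vanishes unless $x$
lies in the interior of $\K$.

\subsection{The inequality at a maximum}

\begin{lemma}\label{lem:touching}
Let $u$ be smooth and positive near two distinct points $x,y\in Z$, and put
$K=-u^{-p}\Delta u$. If $\Psi_u^\delta$ has a positive local maximum at $(x,y)$,
then
\[
 e^{-2\delta}K(y)\le K(x).
\]
\end{lemma}

\begin{proof}
Put $\omega=w(y)-w(x)-\delta$. Let $a,b$ be a comparison pair, and let $\xi^*$
and $J$ refer to the ball $\B(a,b,\omega)$.

\medskip\noindent\textit{Step 1. Fermi coordinates.}
Let $\gamma:[0,d]\to Z$ be a minimizing geodesic from $x$ to $y$. Since it lies
in a flat sector, there is a linear isometry $\R^n\to T_xZ$ that takes $(b-a)/d$
to $\dot\gamma(0)$ and the Euclidean gradients of $x_i'$ and $r$ at $a$ to the
corresponding gradients at $x$. Parallel transport along $\gamma$, followed by
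the normal exponential map, defines a smooth map $\Phi$ from a neighborhood of
the segment $[a,b]$ into $Z$. It satisfies $\Phi(a)=x$ and $\Phi(b)=y$.

On both $Z$ and $\R^n$,
\[
 \nabla^2x_i'=0,\qquad \tfrac12\nabla^2r^2=g-|\dd x'|^2 .
\]
These functions and their gradients therefore solve the same ordinary
differential equations along corresponding geodesics. Hence
$\Pi\circ\Phi=\Pi$.

Let $s$ be arclength along the segment and $\eta$ the normal coordinate. Then
$\Phi^*g_Z=g_{\R^n}+O(|\eta|^2)$, and its $ss$ component is
$1-\operatorname{Rm}(\eta,\dot\gamma,\dot\gamma,\eta)+O(|\eta|^3)$. In
particular, $\hat u=u\circ\Phi$ satisfies $\Delta\hat u(a)=\Delta u(x)$ and
$\Delta\hat u(b)=\Delta u(y)$.

\medskip\noindent\textit{Step 2. The distance.}
For $\xi$ near $a$, write the length of the curve $\Phi([\xi,\xi^*])$ as
$|\xi-\xi^*|+E(\xi)$. The function $E$ is smooth, and
\begin{equation}\label{eq:upper-distance}
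 d(\Phi(\xi),\Phi(\xi^*))\le|\xi-\xi^*|+E(\xi).
\end{equation}
This holds even if $y$ lies in the cut locus of $x$. Let $\eta_0$ be the normal
component of $\xi-a$. The normal component of $\xi^*-b$ is
$e^\omega\eta_0+O(|\xi-a|^2)$. If $j$ is the affine function with $j(0)=1$ and
$j(d)=e^\omega$, Step~1 gives
\[
 E(\xi)=-\frac12\int_0^dj^2
   \operatorname{Rm}(\eta_0,\dot\gamma,\dot\gamma,\eta_0)\dd s+O(|\xi-a|^3).
\]
Consequently
\begin{equation}\label{eq:ricci}
 E(a)=0,\qquad\nabla E(a)=0,\qquad
 \Delta E(a)=-\int_0^dj^2\Ric(\dot\gamma,\dot\gamma)\dd s\le0 .
\end{equation}

\medskip\noindent\textit{Step 3. Comparison with the Kelvin transform.}
Set
\[
 \phi(\xi)=w(\Phi(\xi^*))-w(\Phi(\xi))-\delta-\log J(\xi),\qquad\phi(a)=0 .
\]
Let $\psi(\xi,\alpha,\tau)$ be the value of $\Psi$ for the coordinates $\Pi\xi$
and $\Pi\xi^*$, the distance $|\xi-\xi^*|+\tau$, and the parameter
$\log J(\xi)+\alpha$. By \eqref{eq:same-ball}, $\psi(\xi,0,0)$ is the constant
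$\Psi_u^\delta(x,y)$. By Lemma~\ref{lem:monotone}, $\psi_\alpha>0$ and
$\psi_\tau<0$ near $(a,0,0)$. Using $\Pi\circ\Phi=\Pi$ and
\eqref{eq:upper-distance}, we obtain
\[
 \psi(\xi,\phi(\xi),E(\xi))\le\Psi_u^\delta(\Phi(\xi),\Phi(\xi^*))
 \le\psi(a,0,0)
\]
for $\xi$ near $a$. The left side has a local maximum at $a$. The first
derivative test gives $\nabla\phi(a)=0$. The second then gives
$\psi_\alpha\Delta\phi+\psi_\tau\Delta E\le0$ at $a$. By \eqref{eq:ricci},
$\Delta\phi(a)\le0$.

The Euclidean Kelvin transform $u^*(\xi)=J(\xi)^\beta\hat u(\xi^*)$ equals
$e^{-\beta(\phi+\delta)}\hat u$. Therefore
\[
 e^{2\omega}\frac{\Delta u}{u}(y)=\frac{\Delta u^*}{u^*}(a)
 =\frac{\Delta\hat u}{\hat u}(a)-\beta\Delta\phi(a)\ge\frac{\Delta u}{u}(x).
\]
Since $-\Delta u/u=Ke^{-2w}$, this is the assertion.
\end{proof}

\subsection{A maximum principle}

For a solution, $K$ is constant and Lemma~\ref{lem:touching} is not yet a
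contradiction. Subtracting a small constant from $u$ makes the inequality
strict. The parameter $\delta$ keeps the maximum away from the diagonal.

\begin{proposition}\label{prop:maximum}
Let $\D\subset Z$ be a compact set containing $\K$ in its interior. If $u$ is a
positive solution of \eqref{eq:main} near $\D$, then
\[
 \sup_{\K\times\D}\Psi_u=\max_{\K\times\partial\D}\Psi_u .
\]
\end{proposition}

\begin{proof}
Suppose that the value at some pair exceeds the right side. By continuity away
from the diagonal, the same is true for $\tilde u=u-\nu$, where
$0<\nu<\min_\D u$ is small. Fix $\nu$. Put
$\tilde w=-\beta^{-1}\log\tilde u$ and
$\Psi_*=\sup_{\K\times\D}\Psi_{\tilde u}>0$. The constants below are independent
of $\delta$.

For $\delta>0$, the function $\Psi_{\tilde u}^\delta$ is continuous on
$\K\times\D$ and vanishes near the diagonal. It increases to $\Psi_{\tilde u}$
as $\delta\downarrow0$. Its maximum therefore tends to $\Psi_*$, and for small
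$\delta$ it is attained at an interior pair $(x,y)$. Put $d=d(x,y)$ and
$\omega=\tilde w(y)-\tilde w(x)-\delta$.

The function $\tilde w$ is Lipschitz on $\D$, so $\omega+\delta\le Cd$. By
\eqref{eq:ball}, the balls with parameter in $[\omega,\omega+\delta]$ have radii
bounded below. On them $\Psi\ge\Psi_*/2$. Lemma~\ref{lem:monotone} gives
\begin{equation}\label{eq:delta-small}
 c\,\frac\delta d\le\Psi_{\tilde u}(x,y)-\Psi^\delta_{\tilde u}(x,y)
 \le\Psi_*-\max\Psi^\delta_{\tilde u}\longrightarrow0 .
\end{equation}
The radii are also bounded above, so $\omega\ge cd$.

For $\tilde u$, the function in Lemma~\ref{lem:touching} is
$K=\kappa(1+\nu e^{\beta\tilde w})^p$. On $\D$ the derivative of $\log K$ with
respect to $\tilde w$ has a positive lower bound. Hence
\[
 2\delta\ge\log K(y)-\log K(x)\ge c\,\omega\ge c'd .
\]
This contradicts \eqref{eq:delta-small}.
\end{proof}

\section{The edge and the global classification}\label{sec:global}

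Proposition~\ref{prop:maximum} moves the second point of an extremal pair to the
boundary. We now show that this point cannot reach the edge.

\subsection{Superharmonic functions near the edge}

\begin{lemma}\label{lem:edge}
Let $u$ be smooth, positive and superharmonic on $Z\cap\{|y|<s_0\}$. Then
$\liminf_{y\to0}u>0$. Suppose in addition that
\begin{equation}\label{eq:linear-lower}
 u(y)\ge u_0+A\cdot y'+b_0\,r\cos d_N(\theta,\theta_0)-C|y|^2
\end{equation}
near $0$, for some $u_0\in\R$, $A\in\R^k$, $\theta_0\in N$ and $b_0>0$. Then
$\liminf_{y\to0}u>u_0$.
\end{lemma}

\begin{proof}
Consider the cylinder $Q=\{|y'|<Ls,\ 0<r<s\}$, with $L$ large and then $s$
small. If a bounded harmonic function lies below $u$ on $\partial Q\cap Z$, then
it lies below $u$ in $Q$. To see this, add a small multiple of the harmonic
function $r^{1-l}$ to $u$ and use the maximum principle.

The function $q=|y'|^2-kr^2/(l+1)$ is harmonic. Hence so is
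$L^2s^2-ks^2/(l+1)-q$. It is positive at $0$ and nonpositive for $|y'|=Ls$. A
small multiple of it lies below $u$ for $r=s$. This proves the first assertion.

Put $\chi=\cos d_N(\cdot,\theta_0)$. Laplacian comparison gives
$\Delta_N\chi+l\chi\ge0$ in the sense of distributions, so $\int_N\chi\ge0$. If
the integral vanished, $\chi$ would be an eigenfunction with eigenvalue $l$. The
Lichnerowicz--Obata theorem would then make $N$ the unit sphere. Thus the mean
of $\chi$ equals $3a_0$ with $a_0>0$.

By uniform approximation there are nonconstant eigenfunctions
$\varphi_1,\ldots,\varphi_m$ of $N$ such that $2a_0+\sum_i\varphi_i\le\chi$.
Choose $\gamma_i>0$ so that $r^{\gamma_i}\varphi_i$ is harmonic, and put
\[
 h=a_0s+s\sum_i(r/s)^{\gamma_i}\varphi_i-\frac{a_0}{ns}\,q .
\]
For $r=s$ we have $h\le s(2a_0+\sum_i\varphi_i)\le r\chi$. For $|y'|=Ls$ we have
$h\le(C-a_0L^2/n)s\le-s\le r\chi$, once $L$ is fixed large enough. By
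\eqref{eq:linear-lower} and the comparison above,
\[
 u\ge u_0+A\cdot y'+b_0h-C(L^2+1)s^2\quad\text{in }Q .
\]
Since $h\to a_0s$ as $y\to0$, the second assertion follows by taking $s$ small.
\end{proof}

\begin{lemma}\label{lem:no-edge}
Let $\Omega\subset\overline Z$ be open and contain $\K$. Let $u$ be smooth,
positive and superharmonic on $\Omega\cap Z$, and suppose that
$\Psi_*=\sup\Psi_u>0$. If $\Psi_u(x_j,y_j)\to\Psi_*$, then $y_j$ does not
converge to a point of $\Omega\cap\mathcal S$.
\end{lemma}

\begin{proof}
Suppose that $y_j\to y_0\in\Omega\cap\mathcal S$. After passing to a
subsequence, $x_j\to x\in\K$. The numbers $w(y_j)-w(x_j)$ are bounded above by
Lemma~\ref{lem:edge}. They are bounded away from zero because the balls have
bounded radii. We may assume that they converge to $\omega_0\in(0,\infty)$. Then
\begin{equation}\label{eq:liminf}
 \liminf_{y\to y_0}u\le\lim_ju(y_j)=u(x)e^{-\beta\omega_0}=:u_0,
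\end{equation}
and $\Psi=\Psi_*$ at the limiting values of the variables.

Keep $x$ fixed. By Lemma~\ref{lem:monotone}, the equation $\Psi=\Psi_*$ defines
a smooth function $\omega=W(y',r_y^2,d)$ near these values, with
$\partial_dW>0$. Since $\Psi_u(x,y)\le\Psi_*$, monotonicity in $\omega$ gives
$w(y)-w(x)\le W$ for $y$ near $y_0$. With $d_0=d(x,y_0)$,
formula \eqref{eq:distance} gives
\[
 d(x,y)=d_0+\frac{(y_0'-x')\cdot(y'-y_0')-r_xr_y\cos d_N(\theta_y,\theta_x)}{d_0}
   +O\bigl(d(y,y_0)^2\bigr).
\]
Thus $u(y)\ge u(x)e^{-\beta W}$ implies \eqref{eq:linear-lower}, centered at
$y_0$, with $b_0=\beta u_0r_x\partial_dW/d_0>0$. Lemma~\ref{lem:edge} now
contradicts \eqref{eq:liminf}.
\end{proof}

\subsection{Proof of the global theorem}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Take $\eps_1=\eps_2=\eps$ and suppose that $\Psi_*=\sup_{Z\times Z}\Psi_u>0$.
Apply Proposition~\ref{prop:maximum} to $\D_j=\{r\ge1/j,\ |y|\le j\}$. We obtain
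pairs with $y_j\in\partial\D_j$ and $\Psi_u(x_j,y_j)\to\Psi_*$. By
Lemma~\ref{lem:no-edge}, no subsequence of $y_j$ converges to the edge. Hence
$|y_j|\to\infty$.

The inversion $\iota(x)=(x'/|x|^2,r/|x|^2,\theta)$ is a conformal map of $Z$.
The function $u^\sharp$ defined by $u^\sharp(\iota x)=|x|^{n-2}u(x)$ again
solves \eqref{eq:main}, and $w^\sharp(\iota x)=w(x)-2\log|x|$. Euclidean
inversion takes a comparison pair for $x,y$ to one for $\iota x,\iota y$. It
takes a free ball $\B(a,b,\omega)$ to
\[
 \B\bigl(a/|a|^2,\ b/|b|^2,\ \omega+2\log|a|-2\log|b|\bigr).
\]
Since it exchanges $\rho_1$ and $\rho_2$, we have
$\Psi_{u^\sharp}(\iota x,\iota y)=\Psi_u(x,y)$. Now $\iota y_j\to0$, which
contradicts Lemma~\ref{lem:no-edge} for $u^\sharp$.

Thus $\Psi_u\equiv0$ for every $\eps>0$, and no pair has a free ball. If
$\Pi x=\Pi y$ and $u(x)>u(y)$, then \eqref{eq:ball} gives
$|z''|^2-\lambda^2=r_x^2>0$, so the ball of $(x,y)$ would be free. Therefore $u$
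is constant on each fiber of $\Pi$.
\end{proof}

\section{Asymptotic symmetry and Fowler ends}\label{sec:local}

For a local solution we must also keep the extremal pair away from the outer
boundary. We use two observations.

First, suppose that $\nabla w(x)\ne0$ and let $y\to x$ in this direction. The
radius of the ball of $(x,y)$ tends to $1/|\nabla w(x)|$. So for every
$s>2/|\nabla w(x)|$ there is a pair whose ball satisfies
\begin{equation}\label{eq:small-ball}
 \Pi(\overline\B)\subset\{X:|X-\Pi x|<s\}.
\end{equation}
The image under $\Pi$ of a free ball is the ball of radius $\lambda$ about
$\Pi z$, and $\rho_1,\rho_2$ depend only on this image.

Second, multiplying \eqref{eq:main} by $\varphi^2/u$, with $\varphi$ compactly
supported, gives
\begin{equation}\label{eq:caccioppoli}
 \int\varphi^2\Bigl(\tfrac12|\nabla\log u|^2+\kappa u^{p-1}\Bigr)
 \le2\int|\nabla\varphi|^2 .
\end{equation}
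Together with the Bishop--Gromov inequality, this shows that
\begin{equation}\label{eq:gradient-to-sup}
 |\nabla w|\le C/s\ \text{ on }B(x,s)\Subset Z
 \quad\Longrightarrow\quad u(x)\le C's^{-\beta}.
\end{equation}

\subsection{The upper bound and the angular oscillation}

\begin{proof}[Proof of \eqref{eq:local}]
By Lemma~\ref{lem:edge} and compactness, $m=\inf_{|x|\le3/2}u$ is positive. Take
$\eps_2=1/R$, where $R\le1/8$ will depend only on $m$ and $n$. Then
$\K\subset\{|x|\le R\}$. We claim that $\Psi_u$ vanishes on pairs in
$\Omega=\{|x|<1\}$, for every $\eps_1>0$.

Suppose that its supremum $\Psi_*$ is positive. Proposition~\ref{prop:maximum},
applied to $\{r\ge1/j,\ |y|\le1-1/j\}$, and Lemma~\ref{lem:no-edge} give a
maximizing sequence with $|y_j|\to1$. Since $u(y_j)\ge m$, the radii of the
balls are bounded below. In the limit we obtain a point $x\in\K$ and a ball
$\B=\B(a,b,\omega)$ with
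\[
 \Psi(\B)=\Psi_*,\qquad\Pi a=\Pi x,\qquad|b|=1,\qquad u(x)\ge me^{\beta\omega}.
\]
We have $|z|+\lambda\le R$, so $|b-z|\ge1/2$. By \eqref{eq:ball},
\begin{equation}\label{eq:large-value}
 u(x)\ge m(2\lambda)^{-2\beta},\qquad|\Pi x-\Pi z|\le2\lambda^2\le\lambda/4 .
\end{equation}
If $|\nabla w|>4/\lambda$ at some point of $B(x,\lambda/4)$, then
\eqref{eq:small-ball}, with $s=\lambda/2$, gives a pair whose ball has image
compactly contained in $\Pi(\B)$. Its value of $\Psi$ would exceed $\Psi_*$.
Hence $|\nabla w|\le4/\lambda$ on $B(x,\lambda/4)$, and
\eqref{eq:gradient-to-sup} gives $u(x)\le C\lambda^{-\beta}$. With
\eqref{eq:large-value} this yields $m\le CR^\beta$. For small $R$ this is false,
and the claim follows.

Thus every free ball of a pair in $\Omega$ has $\rho_2\le1/R$. Let
$x=(0,r,\theta)$ with $r\le R/16$. If $|\nabla w(x)|>4/r$, then
\eqref{eq:small-ball}, with $s=r/2$, gives a free ball with
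$\rho_2\ge2/(9r)>1/R$. Therefore
\begin{equation}\label{eq:gradient}
 |\nabla w|\le4/r .
\end{equation}
Next let $\Pi y=\Pi x$ and $\omega=w(y)-w(x)>0$. The ball of this pair has
$z'=0$ and $|z''|^2-\lambda^2=r^2$. It is free, and
$\rho_2=1/(|z''|+\lambda)$. So $R\le|z''|+\lambda\le r+2\lambda$, and
\begin{equation}\label{eq:oscillation}
 w(y)-w(x)\le2\sinh(\omega/2)=d/\lambda\le8r/R .
\end{equation}
By translation in $x'$, \eqref{eq:gradient} and \eqref{eq:oscillation} hold
whenever $|x'|\le1/2$ and $r\le R/16$. Together with
\eqref{eq:gradient-to-sup}, they give \eqref{eq:local}.
\end{proof}

\subsection{Convergence to a Fowler profile}

The remaining argument is the usual one for the Fowler equation; compare
\cite{cgs,kmps}.

\begin{proof}[Completion of the proof of Theorem~\ref{thm:local}]
Let $k=0$, $t=-\log r$ and $V=r^\beta u$. Then
\[
 V_{tt}+\Delta_NV-\beta^2V+\kappa V^p=0 .
\]
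By \eqref{eq:local} and \eqref{eq:gradient}, the average $\bar V$ over $N$ is
bounded, $|\bar V'|\le C\bar V$, and $V-\bar V=O(e^{-t}\bar V)$. Subtracting the
averaged equation and using interior estimates, we find that the first
derivatives of $V-\bar V$ are also $O(e^{-t}\bar V)$. Put
$\mathsf h(X,Y)=\frac12Y^2-\frac12\beta^2(X^2-X^{p+1})$. The quantity
\[
 H=\fint_N\Bigl(\mathsf h(V,V_t)-\tfrac12|\nabla_NV|^2\Bigr)
\]
is independent of $t$. Terms linear in $V-\bar V$ have zero average, so
\begin{equation}\label{eq:ode}
 \mathsf h(\bar V,\bar V')=H+O(e^{-2t}\bar V^2),\qquad
 \bar V''-\beta^2\bar V+\kappa\bar V^p=O(e^{-t}).
\end{equation}

Suppose first that $\liminf_{t\to\infty}\bar V=0$. Since $|\bar V'|\le C\bar V$,
we have $H=0$, and
\[
 (\bar V'/\bar V)^2=\beta^2(1-\bar V^{p-1})+O(e^{-2t}).
\]
For large $t$, $\bar V'$ cannot vanish where $\bar V\le1/2$. There are
arbitrarily large times with $\bar V<1/2$ and $\bar V'<0$. Hence $\bar V$ is
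eventually decreasing, and it decays exponentially. It follows that
$\bar V'/\bar V+\beta$ is integrable. Thus $\bar u=e^{\beta t}\bar V$, and with
it $u$, has a finite positive limit.

Otherwise $\bar V$ is bounded below by a positive constant. A limit of its
translates is then a Fowler profile $v_0$ with $\mathsf h(v_0,v_0')=H$. If $v_0$
is constant, $H$ is the nondegenerate minimum of $\mathsf h$, and \eqref{eq:ode}
gives $\bar V=v_0+O(e^{-t})$. If $v_0$ is not constant, $(\bar V,\bar V')$ lies
within $O(e^{-2t})$ of its orbit. Near this orbit choose a smooth angle function
that takes the value $s$ at $(v_0(s),v_0'(s))$, modulo the period. By
\eqref{eq:ode}, its derivative along $(\bar V,\bar V')$ is $1+O(e^{-t})$. The
angle is therefore $t+\tau+O(e^{-t})$ for a constant $\tau$, and
$\bar V=v_0(t+\tau)+O(e^{-t})$.
\end{proof}

\section{Complete manifolds and the geometric consequences}\label{sec:entire}

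Let $M$ and $u$ be as in Theorem~\ref{thm:entire}. Integrating \eqref{eq:main}
shows that $M$ is noncompact. We use the Bishop--Gromov inequality and the
following weak Harnack inequality. If $F\ge0$ is superharmonic on $B(y,2s)$ and
$0<q<n/(n-2)$, then
\begin{equation}\label{eq:weak-harnack}
 \Bigl(\fint_{B(y,s)}F^q\Bigr)^{1/q}\le C(n,q)\inf_{B(y,s)}F .
\end{equation}
It follows by Moser iteration, as in \cite[Theorem 8.18]{gt}, from the scale
invariant Sobolev and Poincar\'e inequalities for $\Ric\ge0$ \cite{sc}.

\subsection{A growth lemma}

Put
\[
 f=u^{-1/\beta},\qquad P=\frac{|\nabla f|^2+1}{f},\qquad
 \sigma(y,s)=\sup_{B(y,s)}f .
\]
Equation~\eqref{eq:main} becomes $\Delta f=\frac n2P$. Applying the Bochner
formula to $fP=|\nabla f|^2+1$ gives the known identity
\begin{equation}\label{eq:P}
 u^{-2}\operatorname{div}(u^2\nabla P)
 =\frac2f\Bigl(\bigl|\nabla^2f-\tfrac12Pg\bigr|^2+\Ric(\nabla f,\nabla f)\Bigr)
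 \ge0 .
\end{equation}

\begin{lemma}\label{lem:growth}
There are $\delta_0,c_*>0$, depending only on $n$, with the following property.
If $\sigma(y,s)=\delta_0P(y)s^2$, then
\[
 \sup_{B(y,s)}P\ge(1+c_*)P(y).
\]
\end{lemma}

\begin{proof}
Write $B_s=B(y,s)$, $P_0=P(y)$, $P_1=\sup_{B_s}P$, $\sigma=\sigma(y,s)$ and
$m=\inf_{B_s}u=\sigma^{-\beta}$. We may assume that $P_1\le2P_0$.

\medskip\noindent\textit{Step 1. A superharmonic function.}
Since $P/f=\beta^{-2}|\nabla\log u|^2+u^{p-1}$, inequality
\eqref{eq:caccioppoli} gives
\[
 \fint_{B_{s/2}}P\le C\sigma s^{-2}=C\delta_0P_0 .
\]
Fix $\delta_0<1$ so that $C\delta_0\le1/4$. Then $P\le P_0/2$ on at least half
of $B_{s/2}$. The function $F=u(P_1-P)$ is nonnegative on $B_s$, and
\eqref{eq:P} gives
\[
 \Delta F=(P_1-P)\Delta u-u^{-1}\operatorname{div}(u^2\nabla P)\le0 .
\]
By \eqref{eq:weak-harnack},
\begin{equation}\label{eq:F-lower}
 u(P_1-P)\ge c_1mP_0\quad\text{on }B_{s/2},\qquad c_1=c_1(n)>0 .
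\end{equation}

\medskip\noindent\textit{Step 2. A superlevel set of $u$.}
We claim that there is $T=T(n)$ such that no curve from $y$ to
$\partial B_{s/4}$ lies in $\{u>Tm\}$. Suppose that such a curve exists, and
stop it when it first reaches $\partial B_{s/4}$. On it,
$f\le T^{-1/\beta}\sigma$. Put
\[
 s_1=(T^{-1/\beta}\sigma/P_0)^{1/2}=T^{-1/(n-2)}\delta_0^{1/2}s ,
\]
which is less than $s/16$ for large $T$. On $B_s$ we have
$|\nabla\sqrt f|^2\le P/4\le P_0$. Hence $f\le4T^{-1/\beta}\sigma$, that is,
$u\ge4^{-\beta}Tm$, within distance $s_1$ of the curve. This neighborhood
contains at least $cs/s_1$ disjoint balls of radius $s_1$. Each has volume at
least $c(s_1/s)^n|B_s|$. Apply \eqref{eq:weak-harnack} to $u$ with
$q=(n-\frac12)/(n-2)$. We obtain
\[
 c\,T^{q}\,T^{-(n-1)/(n-2)}m^q\le\fint_{B_s}u^q\le Cm^q .
\]
The total power of $T$ is positive, so this is impossible for large $T$.

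\medskip\noindent\textit{Step 3. The conclusion.}
There is $y_1\in B_{s/2}$ with $u(y_1)\le Tm$ and $P(y_1)\ge P_0$. If
$u(y)\le Tm$, take $y_1=y$. Otherwise, by Step~2, the component of $\{u>Tm\}$
containing $y$ lies in $B_{s/4}$. The maximum principle for \eqref{eq:P}
provides $y_1$ on its boundary. Evaluating \eqref{eq:F-lower} at $y_1$ gives
$Tm(P_1-P_0)\ge c_1mP_0$.
\end{proof}

\subsection{The Harnack inequality and rigidity}

\begin{proposition}\label{prop:harnack}
There is $C=C(n)$ such that, for all $x\in M$ and $R>0$,
\begin{equation}\label{eq:P-bound}
 P(x)\le CR^{-2}\sigma(x,R).
\end{equation}
In particular, $u(x)\inf_{B(x,R)}u\le C^\beta R^{2-n}$.
\end{proposition}

\begin{proof}
The second assertion follows from the first because $1/f\le P$. Put
$\sigma=\sigma(x,R)$ and suppose that $P(x)\ge A\sigma R^{-2}$. Set
\[
 R_j=(A\delta_0)^{-1/2}(1+c_*)^{-j/2}R ,
\]
and take $A=A(n)$ so large that $\sum_{j\ge0}R_j<R/2$. Starting with $y_0=x$, we
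construct points with
\[
 d(y_j,y_{j+1})\le R_j,\qquad P(y_j)\ge(1+c_*)^jP(x).
\]
Given $y_j$, the ball $B(y_j,R_j)$ lies in $B(x,R)$. Therefore
$\sigma(y_j,R_j)\le\sigma\le\delta_0P(y_j)R_j^2$. The quotient
$\sigma(y_j,s)/s^2$ is continuous and tends to infinity as $s\to0$. So the
hypothesis of Lemma~\ref{lem:growth} holds for some $s\le R_j$, and the lemma
supplies $y_{j+1}$. Thus $P$ is unbounded on a compact ball, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entire}]
Fix $o\in M$. By Laplacian comparison, $d(o,\cdot)^{2-n}$ is subharmonic away
from $o$. The maximum principle gives $u\ge c(1+d(o,\cdot))^{2-n}$, that is,
$f\le C(1+d(o,\cdot))^2$. Letting $R\to\infty$ in \eqref{eq:P-bound}, we find
that $P$ is bounded on $M$. Since $1/f\le P$, so is $u$. By
\eqref{eq:weak-harnack} with $q=1$ and Proposition~\ref{prop:harnack},
\[
 \int_{B(o,R)}u^2\le C\int_{B(o,R)}u\le CR^n\inf_{B(o,R)}u\le CR^2 .
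\]
Let $\varphi_R$ be the logarithmic cutoff between the radii $R$ and $R^2$.
Summing over dyadic annuli gives $\int u^2|\nabla\varphi_R|^2\le C/\log R$. Test
\eqref{eq:P} with $u^2\varphi_R^2P$ to obtain
\[
 \int u^2\varphi_R^2|\nabla P|^2\le4\sup P^2\int u^2|\nabla\varphi_R|^2
 \longrightarrow0 .
\]
Hence $P$ is a positive constant, and \eqref{eq:P} gives
$\nabla^2f=\frac12Pg$. A complete manifold with such a function is Euclidean
\cite{tashiro}. With $\mu=2/P$, the definition of $P$ gives
$f=(\mu^2+|x-x_0|^2)/(2\mu)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:yamabe}]
(i) Write the metric as $u^{4/(n-2)}g$. Theorem~\ref{thm:entire} excludes
positive scalar curvature. If the scalar curvature is zero, $u$ is a positive
harmonic function. If it is negative, $\Delta u=cu^p$ with $c>0$. On a complete
manifold with $\Ric\ge0$, the first equation has only constant positive
solutions and the second has none \cite{cy}.

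(ii) Take $k+1=\dim\Sigma$. The metric $g_Z$ is Ricci-flat, and $r^{-2}g_Z$ is
the product metric on $\mathbb H^{k+1}\times N$. After a constant rescaling, the
given metric lifts to $u^{4/(n-2)}g_Z$ with $u$ a solution of \eqref{eq:main}.
Its conformal factor relative to the product is $r^\beta u$. By
Theorem~\ref{thm:global}, this is independent of $\theta$.

(iii) By (ii), the conformal factor is a positive $T$-periodic function of $t$.
For such functions the Yamabe equation is \eqref{eq:fowler}.
\end{proof}

\end{document}
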